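\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm,bottom=2.8cm,top=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Curvature of K\"ahler-Einstein metrics on domains]{Curvature of K\"ahler-Einstein metrics on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complete K\"ahler-Einstein metric of a bounded pseudoconvex domain in $\C^n$, $n\geq 3$, can have unbounded curvature even when the boundary is smooth and real algebraic. At boundary points modelled on Kohn's special domains, we determine exactly when the curvature stays bounded around the inner normal. This happens if and only if the log canonical threshold of the defining ideal is computed by a single divisor and that divisor comes from a weighted blow-up.
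\end{abstract}

\maketitle

\section{Introduction}

The K\"ahler-Einstein metric is one of the basic invariant metrics of a bounded domain. By the theorems of Cheng-Yau \cite{CY} and Mok-Yau \cite{MY}, every bounded pseudoconvex domain $\Omega\subset\C^n$ carries a unique complete K\"ahler metric $\omega$ with $Ric(\omega)=-\omega$. In any system of holomorphic coordinates it is given by a solution of
\begin{equation}\label{ke}
\omega=\ddbar u,\qquad \det(u_{j\bar k})=e^u .
\end{equation}

When $\partial\Omega$ is smooth and strictly pseudoconvex, the curvature of $\omega$ is asymptotic to that of the ball \cite{CY}; see \cite{Go} for a local version. The curvature is also bounded on the Thullen domains \cite{Bl} and on all domains with the uniform squeezing property \cite{Ye}, which include the bounded convex domains \cite{KZ}. Wu and Yau \cite{WY} prove the same when the domain admits a complete K\"ahler metric with negatively pinched holomorphic sectional curvature.

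Much less is known on a general weakly pseudoconvex domain. Obstructions to negative pinching are given in \cite{BGZ, Ch}. Herbort found domains of finite type on which the Bergman kernel has logarithmic growth factors \cite{H1}, or on which the Bergman metric has unbounded curvature \cite{H2}. These results do not decide whether the K\"ahler-Einstein metric of a smoothly bounded pseudoconvex domain has bounded curvature. To our knowledge this question has been open even for real analytic boundaries. Our first theorem answers it in the negative.

\begin{theorem}\label{main1}
For $n\geq 3$, let
$$\Omega=\Big\{z\in\C^n ~:~ |z_1z_2|^2+|z_1|^6+|z_2|^6+\sum_{j=3}^{n}|z_j|^2<1\Big\}.$$
This is a bounded pseudoconvex domain with smooth real algebraic boundary, and the following hold.
\begin{enumerate}
\item The holomorphic sectional curvature of the complete K\"ahler-Einstein metric of $\Omega$ is unbounded from above and from below.
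\item There is no complete K\"ahler metric $\hat\omega$ on $\Omega$ with bounded curvature and $Ric(\hat\omega)\leq-\hat\omega$.
\end{enumerate}
\end{theorem}

For $n=3$ this is a bounded form of the domain in \cite{H1}. The behavior in Theorem \ref{main1} is governed by an algebraic condition on the boundary point, and a few definitions are needed to state it. We write $m=n-1$, and $\fm$ denotes the maximal ideal of $\mathcal O=\mathcal O_{\C^m,0}$.

\begin{defn}\label{model}
Let $\fa=(F_1,\dots,F_I)\subset\mathcal O$ be an ideal with zero set $\{0\}$. We say that $\Omega$ is modelled on $\fa$ at $o\in\partial\Omega$ if there are holomorphic coordinates $(z,w)\in\C^m\times\C$ centered at $o$ and a constant $C_0\geq1$ such that, near $o$,
\begin{equation}\label{incl}
\{\re w>C_0|F(z)|^2\}\subset\Omega\subset\{\re w>C_0^{-1}|F(z)|^2\}.
\end{equation}
We then set $p_\delta=(0,\delta)\in\Omega$ for small $\delta>0$.
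\end{defn}

The basic examples are the special domains $\{\re w>|F(z)|^2\}$ of Kohn \cite{Ko}. A domain of the form $\{|F(z)|^2+|z_n|^2<1\}$ is also modelled on $\fa$ at $(0,1)$, as one sees by taking $w=(1-z_n)/(1+z_n)$.

For a prime divisor $E$ on a smooth birational model $\pi:Y\to(\C^m,0)$, let $A(E)=1+\ord_E(\det\pi')$ be its log discrepancy. The log canonical threshold of $\fa$ is
$$c=\min_E\frac{A(E)}{\ord_E\fa}=\sup\{s~:~|F|^{-2s}\textnormal{ is integrable near }0\},$$
and $E$ is said to compute $c$ if it attains the minimum (see \cite{DK}). Let $k\geq1$ be the largest number of divisors computing $c$ that pass through one point of a log resolution of $\fa$. Then
\begin{equation}\label{vol}
\vol\{|F|^2<\varepsilon\}\asymp\varepsilon^c\Big(\log\frac1\varepsilon\Big)^{k-1}\qquad(\varepsilon\to0),
\end{equation}
so $k$ does not depend on the resolution.

\begin{defn}
Let $v_E=\ord_E/\ord_E\fa$. The divisor $E$ is monomial if there are local coordinates $x_1,\dots,x_m$ at $0$ and weights $a_1,\dots,a_m>0$ such that
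$$v_E\Big(\sum c_\alpha x^\alpha\Big)=\min\{\langle\alpha,a\rangle~:~c_\alpha\neq0\}.$$
\end{defn}

In other words, $E$ is the exceptional divisor of a weighted blow-up. If a monomial divisor computes $c$, then $c=\sum a_j$. We measure curvature by the radius
$$r_\omega(p)=\sup\{r\in(0,1]~:~|Rm(\omega)|\leq r^{-2}\textnormal{ on }B_\omega(p,r)\}.$$
The following dichotomy is the main result of the paper.

\begin{theorem}\label{main2}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain modelled on $\fa$ at a boundary point, and let $\omega$ be its complete K\"ahler-Einstein metric.
\begin{enumerate}
\item Suppose that exactly one divisor computes $c$ and that it is monomial, with coordinates $x_j$ and weights $a_j$. Then there exist $r,C>0$ such that for all small $\delta$ we have $r_\omega(p_\delta)\geq r$ and
$$C^{-1}\omega\leq\sum_{j=1}^m\frac{i\,dx_j\wedge d\bar x_j}{\delta^{a_j}}+\frac{i\,dw\wedge d\bar w}{\delta^2}\leq C\omega\qquad\textnormal{on }B_\omega(p_\delta,r).$$
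\item In every other case, $r_\omega(p_\delta)\to0$ as $\delta\to0$. Furthermore,
\begin{equation}\label{rate}
r_\omega(p_\delta)\leq C\Big(\log\frac1\delta\Big)^{-\frac{k-1}{2n}}.
\end{equation}
\end{enumerate}
\end{theorem}

The condition in (1) is automatic when $m=1$, so $n=3$ is the lowest dimension in which the second alternative occurs. The condition does not force the weighted homogeneous model to be of finite type. For instance, it holds at $(0,0,1)$ for the domain
\begin{equation}\label{edi}
\{|z_1z_2(z_1-z_2)|^2+|z_1|^8+|z_2|^8+|z_3|^2<1\},
\end{equation}
whose model contains complex lines, and on which Edigarian \cite{Ed} has shown that the Carath\'eodory and Kobayashi metrics are not comparable. On the other hand, uniqueness of the divisor is not enough. In Section \ref{sec5} we give a domain in $\C^4$ with a unique divisor for which $r_\omega(p_\delta)$ decays like a power of $\delta$.

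Theorem \ref{main2} describes a metric neighborhood of the inner normal. It does not assert a curvature bound along tangential approach, and it does not cover boundary points of finite type that are not modelled on an ideal.

A point with bounded curvature lies at the center of a holomorphic chart of definite size, which need not be injective. Part (2) starts from the following two estimates, whose logarithmic factors do not match when $k\geq2$. Here $\B$ is the unit ball of $\C^n$, and $u$ and the Jacobians are taken in the coordinates $(z,w)$.

\begin{prop}\label{main3}
In the setting of Theorem \ref{main2}, there exists $C>0$ such that the following hold for all small $\delta$.
\begin{enumerate}
\item $e^{u(p_\delta)}\leq C\delta^{-2-c}\big(\log\frac1\delta\big)^{-2(k-1)}$.
\item $|\det\Phi'(0)|^2\leq C\delta^{2+c}\big(\log\frac1\delta\big)^{k-1}$ for every locally biholomorphic map $\Phi:\B\to\Omega$ with $\Phi(0)=p_\delta$.
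\end{enumerate}
\end{prop}

For the second estimate we use the $L^2$ extension lemma with which Guan and Zhou \cite{GZ} bound the volumes of sublevel sets from below. When $k=1$, the same lemma shows that the charts are injective on a ball of fixed size. Peak sections, as in Tian \cite{Ti}, then produce the monomial coordinates. For part (1) of Theorem \ref{main2}, we compare $\omega$ with the solution of an auxiliary complex Monge-Amp\`ere equation controlled by Ko\l odziej's estimate \cite{K}, and we combine this estimate with the Schwarz lemma. Both techniques appear, for compact manifolds, in Fu-Guo-Song \cite[Section 2]{FGS}.

\section{Proof of Proposition \ref{main3}}\label{sec2}

We fix $W=\{|z|<r_0,\ |w|<r_0\}$ so small that the coordinates are defined near $\overline W$, that (\ref{incl}) holds on $\overline W$, and that $F$ is holomorphic with no zero other than $0$ on $\{|z|\leq2r_0\}$. We write
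$$\ell=\log\frac1\delta .$$
Throughout the paper $\delta$ is small, and constants are independent of $\delta$. The Euclidean K\"ahler form in the coordinates under discussion is denoted by $\theta$.

We use three standard facts about $\omega$.
\begin{itemize}
\item By Yau's Schwarz lemma \cite{Y2}, $\omega\geq C^{-1}\theta$ on $\Omega\cap\overline W$. In particular $u\geq-C$ there.
\item By \cite{MY}, $u\to+\infty$ at $\partial\Omega\cap\overline W$.
\item By the Schwarz lemma for volume forms, every holomorphic map $\Pi$ from the unit polydisc $\D^n$ to $\Omega\cap W$ satisfies
\begin{equation}\label{ahl}
e^{u(\Pi(0))}|\det\Pi'(0)|^2\leq2^n.
\end{equation}
\end{itemize}

We also fix an arbitrary log resolution $\pi$ of $\fa$. In suitable local coordinates $y$ on it,
\begin{equation}\label{res}
|F\circ\pi|\asymp\prod|y_j|^{b_j},\qquad|\det\pi'|\asymp\prod|y_j|^{A_j-1},\qquad A_j\geq cb_j,
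\end{equation}
with equality $A_j=cb_j$ exactly when $\{y_j=0\}$ computes $c$. Divisors with $b_j>0$ are mapped to the origin. In the variables $s_j=-2b_j\log|y_j|$, the volume in (\ref{vol}) is comparable to a finite sum of integrals of $\exp(-\sum A_js_j/b_j)$ over sets $\{s_j>0,\ \sum s_j>\log(1/\varepsilon)+O(1)\}$. This gives (\ref{vol}).

Let $E_1,\dots,E_k$ be divisors computing $c$ with nonempty intersection. At a general point of the intersection, choose coordinates $y$ on a neighborhood of the closed polydisc of radius $2$, such that $E_j=\{y_j=0\}$ and (\ref{res}) involves only $y_1,\dots,y_k$. For a small constant $\kappa>0$, define $\sigma_j$ by $\sigma_j^{b_j}=\kappa\delta^{1/(2k)}$ and let
$$Q_\delta=\{|y_j|\leq\sigma_j\textnormal{ for }j\leq k,\ \ |y_j|\leq1\textnormal{ for }j>k\}.$$

\begin{lemma}\label{upper}
There exist $\kappa,C>0$ such that for $y\in Q_\delta$ and $|w-\delta|\leq\delta/4$ we have $(\pi(y),w)\in\Omega$ and
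$$e^{u(\pi(y),w)}\leq C\delta^{-2-c}\ell^{-2(k-1)}.$$
\end{lemma}

\begin{proof}
On $Q_\delta$ we have $|F\circ\pi|^2\leq C\kappa^{2k}\delta$, so the first claim follows from (\ref{incl}) when $\kappa$ is small. The function $u(\pi(y),w)$ is plurisubharmonic in $y$. It therefore suffices to prove the estimate at a point $(y^0,w^0)$ with $|y^0_j|=\sigma_j$ for all $j\leq k$.

For $t\in\D^n$, put
$$\lambda_j=\frac{\ell}{4k^2}\,t_j\quad(2\leq j\leq k),\qquad\lambda_1=t_1-\sum_{j=2}^k\lambda_j,$$
and define
$$y_j=y_j^0e^{\lambda_j/b_j}\quad(j\leq k),\qquad y_j=y_j^0+t_j\quad(k<j\leq m),\qquad w=w^0+\frac\delta4t_n.$$
For $j\leq k$ we have $|y_j|^{b_j}\leq e\kappa\delta^{1/(4k)}<1$, so $y$ stays in the coordinate polydisc. Since $\sum\lambda_j=t_1$, we also have $\prod_{j\leq k}|y_j|^{b_j}\leq e\kappa^k\delta^{1/2}$. Hence $\Pi(t)=(\pi(y),w)$ maps $\D^n$ into $\Omega\cap W$ if $\kappa$ is small. By (\ref{res}),
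$$|\det\Pi'(0)|\asymp\delta\,\ell^{k-1}\prod_{j\leq k}\sigma_j^{cb_j}\asymp\delta^{1+c/2}\ell^{k-1}.$$
The lemma now follows from (\ref{ahl}).
\end{proof}

Taking $y=0$ and $w=\delta$ proves part (1) of Proposition \ref{main3}. For part (2) we need the following result of Guan and Zhou \cite{GZ}.

\begin{lemma}\label{ext}
Let $\Psi$ be a negative plurisubharmonic function on $\B$, let $T>0$, and let $f$ be holomorphic and square integrable on $\{\Psi<-T\}$. Then there exists a holomorphic function $h$ on $\B$ with
$$\int_\B|h|^2\leq4e^{T+1}\int_{\{\Psi<-T\}}|f|^2,\qquad\int_{\{\Psi<-T-1\}}|h-f|^2e^{-\Psi}<\infty.$$
\end{lemma}

\begin{proof}
Let $b$ be the continuous function that equals $0$ on $(-\infty,-T-1]$, equals $1$ on $[-T,\infty)$ and is linear in between. Let $V(s)=\int_0^sb$. In the form given in \cite[Lemma 2.1]{Gu}, with both weights equal to $\Psi$, the Guan-Zhou lemma provides a holomorphic function $h$ on $\B$ such that
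$$\int_\B|h-(1-b(\Psi))f|^2e^{V(\Psi)-\Psi}\leq\int_{\{-T-1<\Psi<-T\}}|f|^2e^{-\Psi}.$$
Both claims follow, because $V(s)\geq\max(s,-T-1)$ for $s\leq0$.
\end{proof}

We call a locally biholomorphic map $\Phi:\B\to\Omega$ an \emph{admissible chart} at $p_\delta$ if
$$\Phi(0)=p_\delta,\qquad\Phi(\B)\subset W\cap\{|w-\delta|<\delta/2\}.$$
On the image of such a chart, $|F|^2<2C_0\delta$ by (\ref{incl}). There is a fixed $\epsilon_0>0$ such that $t\mapsto\Phi(\epsilon_0t)$ is admissible for every locally biholomorphic $\Phi:\B\to\Omega$ with $\Phi(0)=p_\delta$. Indeed, $\Omega$ is bounded, so $\Phi$ maps a ball of fixed radius into $W$. On that ball $w\circ\Phi$ has positive real part, and the classical Schwarz lemma applies to it.

\begin{lemma}\label{jac}
There exists $C>0$ with the following property. Let $\Phi$ be an admissible chart at $p_\delta$, let $J=\det\Phi'$, and assume that $|J(0)|\geq\delta^{2+c}$. Then
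\begin{equation}\label{jac1}
|J(0)|^2\leq C\delta^{2+c}\ell^{k-1}.
\end{equation}
If in addition $\Phi(t_*)=p_\delta$ for some $t_*$ with $0<|t_*|\leq1/2$, then
\begin{equation}\label{jac2}
|J(0)|^2\leq C|t_*|^2\,\delta^{2+c}\ell^{k-1}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the plurisubharmonic function on $W$ given by
$$\Psi=2\log\max\Big\{\Big(\frac{|F(z)|^2}{2C_0\delta}\Big)^c,\ \frac{|w-\delta|^2}{\delta^2}\Big\}.$$
It is negative on $\Phi(\B)$. Its sublevel sets
$$P_T=\{\Psi<-T\}=\{|F|^2<2C_0\delta e^{-T/(2c)}\}\times\{|w-\delta|^2<\delta^2e^{-T/2}\}$$
shrink to $p_\delta$ as $T\to\infty$. By (\ref{vol}),
\begin{equation}\label{pt}
e^T\vol(P_T)\asymp\delta^{2+c}(\ell+T)^{k-1}.
\end{equation}
In particular $\int^\infty e^T\vol(P_T)\,dT=\infty$, so $e^{-\Psi}$ is not integrable near $p_\delta$.

The map $\Phi$ is bounded. By Cauchy's estimates and the inverse function theorem, it has a holomorphic inverse branch $\Gamma$, with $\Gamma(p_\delta)=0$, on the Euclidean ball about $p_\delta$ of radius $C^{-1}|J(0)|^2\geq C^{-1}\delta^{4+2c}$. Since $\fa$ contains a power of $\fm$, there is a fixed $K$ such that $P_T$ lies in this ball for $T=K\ell$.

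For this $T$, the set $\Gamma(P_T)$ is open and closed in $\Phi^{-1}(P_T)$. Define $f=J$ on $\Gamma(P_T)$ and $f=0$ on the rest of $\Phi^{-1}(P_T)$. Then $f$ is holomorphic and $\int|f|^2=\vol(P_T)$. Lemma \ref{ext}, applied to $\Psi\circ\Phi$, and (\ref{pt}) give a holomorphic function $h$ with
$$\int_\B|h|^2\leq C\delta^{2+c}\ell^{k-1}.$$
The function $e^{-\Psi\circ\Phi}$ is not integrable near any point of $\Phi^{-1}(p_\delta)$, so $h=f$ at all these points. Thus $h(0)=J(0)$, and $h$ vanishes at every other preimage of $p_\delta$. The estimates (\ref{jac1}) and (\ref{jac2}) follow from the interior bounds for $h$ and $dh$ on $\{|t|\leq1/2\}$.
\end{proof}

The bound (\ref{jac1}) is trivial when $|J(0)|<\delta^{2+c}$, so it holds for all admissible charts. Applying it to $\Phi(\epsilon_0t)$ finishes the proof of Proposition \ref{main3}. \qed

\section{Proof of Theorem \ref{main2} (2)}

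We begin with the charts provided by a curvature bound.

\begin{lemma}\label{chart}
There exists $C>0$ such that for $r=r_\omega(p_\delta)$ there is an admissible chart $\Phi$ at $p_\delta$ with
\begin{equation}\label{qi}
C^{-1}r^2\theta\leq\Phi^*\omega\leq Cr^2\theta.
\end{equation}
In particular,
\begin{equation}\label{ej}
e^{u(p_\delta)}|\det\Phi'(0)|^2\asymp r^{2n}.
\end{equation}
\end{lemma}

\begin{proof}
The metric $r^{-2}\omega$ is Einstein and has curvature at most $1$ on its unit ball about $p_\delta$. Shi's local estimates \cite{S1} bound all covariant derivatives of its curvature on the ball of radius $1/2$. Pull back the metric and the complex structure by the exponential map to a tangent ball of definite radius. The construction of Tian-Yau \cite[Proposition 1.2]{TY} (see also \cite[Theorem 9]{WY}) uses the curvature bounds only on this ball. It gives holomorphic coordinates of definite size in which the metric is uniformly equivalent to $\theta$. Composing with the exponential map and with a fixed dilation, we obtain $\Phi$.
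\end{proof}

Proposition \ref{main3} and (\ref{ej}) give $r_\omega(p_\delta)^{2n}\leq C\ell^{-(k-1)}$, which is (\ref{rate}).

For the rest of this section we assume that $r_\omega(p_\delta)$ is bounded below along some sequence $\delta\to0$, and we consider only these values of $\delta$. We must show that exactly one divisor computes $c$ and that it is monomial. By (\ref{rate}) we have $k=1$. Let $\Phi$ be the chart of Lemma \ref{chart} and let $J=\det\Phi'$. Proposition \ref{main3} and (\ref{ej}) now give
\begin{equation}\label{sharp}
|J(0)|^2\asymp\delta^{2+c}.
\end{equation}

\begin{lemma}\label{inj}
There exists $\rho>0$, independent of $\delta$, such that $\Phi$ is injective on $\{|t|<\rho\}$.
\end{lemma}

\begin{proof}
By (\ref{jac2}) and (\ref{sharp}), there is a fixed $\rho_0\in(0,1/2]$ such that $0$ is the only preimage of $p_\delta$ in $\{|t|<\rho_0\}$. Suppose that $\Phi(t')=\Phi(t'')$ with $|t'|,|t''|<\rho$. The image of the segment from $t'$ to $0$ is a path of $\omega$-length at most $C\rho$. By (\ref{qi}), if $\rho$ is small, this path has a lift that starts at $t''$ and stays in $\{|t|<C'\rho\}$. The lift ends at a preimage of $p_\delta$, which must be $0$ once $C'\rho<\rho_0$. Two lifts of one path with a common endpoint coincide, so $t'=t''$.
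\end{proof}

We may therefore regard $t=(t_1,\dots,t_n)$ as coordinates on $\Phi(\{|t|<\rho\})$.

Let $\mathcal E$ be the finite set of divisors computing $c$ on our log resolution. For each $E\in\mathcal E$ we fix coordinates $y=(y_1,y')$ as in Lemma \ref{upper}, with $k=1$ and $E=\{y_1=0\}$. We write $b_E=\ord_E\fa$ and $\sigma_E=(\kappa\delta^{1/2})^{1/b_E}$. Norms of $y'$ are maximum norms.

\begin{lemma}\label{peak}
There exist $C>0$ and holomorphic functions $h_1,\dots,h_n$ on $\Omega\cap W$ such that $dh_i=dt_i$ at $p_\delta$ and, for every $E\in\mathcal E$,
$$|h_i(\pi(y),w)|\leq C\qquad\textnormal{whenever }|y_1|\leq\sigma_E/2,\ \ |y'|\leq1/2,\ \ |w-\delta|\leq\delta/8.$$
\end{lemma}

\begin{proof}
Let $\chi(t)$ be a fixed cut-off function supported in $\{|t|<\rho\}$, with $0\leq\chi\leq1$ and $\chi=1$ near $0$. Extend $\varphi=(n+1)\chi\log|t|^2$ by zero to $\Omega$. Then $\varphi\leq0$, and $\ddbar\varphi\geq-C\omega$ by (\ref{qi}). Fix an integer $d\geq C+2$. The metric on $K_\Omega^{d-1}$ induced by $\omega$ and twisted by $e^{-\varphi}$ has curvature at least $\omega$.

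Write $dt=dt_1\wedge\dots\wedge dt_n$. The form $\bar\partial(\chi t_i(dt)^d)$ is supported away from $t=0$ and has bounded weighted $L^2$ norm. H\"ormander's estimate \cite{De} lets us correct $\chi t_i(dt)^d$ to a holomorphic section $s_i$ of $K_\Omega^d$. The singularity of $\varphi$ forces the correction to vanish to second order at $p_\delta$. Hence
$$s_i=(t_i+O(|t|^2))(dt)^d,\qquad\int_\Omega|s_i|_\omega^2\,\omega^n\leq C.$$

On $\Omega\cap W$ write $s_i=J(0)^{-d}h_i\,(dz\wedge dw)^d$. Then $dh_i=dt_i$ at $p_\delta$, and
$$\int_{\Omega\cap W}|h_i|^2e^{-(d-1)u}\,dV(z,w)\leq C|J(0)|^{2d}\leq C\delta^{d(2+c)}.$$
We restrict this integral to $\pi(Q_\delta)\times\{|w-\delta|\leq\delta/4\}$, where $e^u\leq C\delta^{-2-c}$ by Lemma \ref{upper}. Since $\pi$ is injective outside a set of measure zero, we obtain
$$\int_{Q_\delta\times\{|w-\delta|\leq\delta/4\}}|h_i(\pi(y),w)|^2\,|y_1|^{2cb_E-2}\,dV(y,w)\leq C\delta^{2+c}\leq C\delta^2\sigma_E^{2cb_E}.$$
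The mean value inequality gives the desired bound when $|y_1|=\sigma_E/2$. The maximum principle extends it to $|y_1|\leq\sigma_E/2$.
\end{proof}

The next lemma is well known. We include the short proof.

\begin{lemma}\label{mono}
Let $E\in\mathcal E$, and let $x_1,\dots,x_m$ be local coordinates centered at $0$. Then $\sum_jv_E(x_j)\leq c$. If equality holds, then $E$ is monomial in these coordinates.
\end{lemma}

\begin{proof}
Write $x_j\circ\pi=y_1^{e_j}\phi_j(y)$ with $e_j=\ord_Ex_j$, and let $\pi_0(y)=(y_1^{e_j}\phi_j(0,y'))_j$. The Jacobian of $\pi_0$ has the form $y_1^{\sum e_j-1}J_0(y')$. The Jacobian of $x\circ\pi$ differs from it by $O(y_1^{\sum e_j})$. Hence $\sum e_j\leq A(E)=cb_E$.

If equality holds, then $J_0\not\equiv0$, so the image of $\pi_0$ has nonempty interior. Let $g\in\mathcal O$ be nonzero, and let $g_0$ be its lowest order part for the weights $e_j$, of degree $e$. Then $g\circ\pi=g_0\circ\pi_0+O(y_1^{e+1})$, and $g_0\circ\pi_0=y_1^eg_0(\phi(0,y'))\not\equiv0$. Therefore $\ord_Eg=e$.
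\end{proof}

Let $\underline v=\min_{E\in\mathcal E}v_E$. For a nonzero covector $\xi\in\fm/\fm^2$, put
$$\overline v(\xi)=\max\{\underline v(g)~:~g\in\fm,\ dg(0)=\xi\}.$$
The maximum exists, because $\underline v$ takes discrete values and $\underline v(g)\leq c$ by Lemma \ref{mono}. The sets $\{\overline v\geq a\}\cup\{0\}$ form a flag of subspaces. We choose a basis adapted to this flag, together with representatives $x_1,\dots,x_m\in\fm$ that attain the maxima. They form a coordinate system which does not depend on $\delta$. Setting $a_j=\underline v(x_j)$, we have
\begin{equation}\label{adapt}
\underline v(g)>a_j\quad\Longrightarrow\quad\frac{\partial g}{\partial x_j}(0)=0.
\end{equation}

\begin{lemma}\label{deriv}
There exists $C>0$ such that for all $i$ and $j$,
$$\Big|\frac{\partial h_i}{\partial x_j}(p_\delta)\Big|\leq C\delta^{-a_j/2},\qquad\Big|\frac{\partial h_i}{\partial w}(p_\delta)\Big|\leq C\delta^{-1}.$$
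\end{lemma}

\begin{proof}
The second bound follows from Lemma \ref{peak} and Cauchy's estimate in $w$.

For $g\in\mathcal O$ and $E\in\mathcal E$, expand $g\circ\pi=\sum_eg_{E,e}(y')y_1^e$. The coefficients are holomorphic on $\{|y'|\leq1\}$, since $\pi(E)=\{0\}$. Define
$$\|g\|_j=\sum_{E\in\mathcal E}\ \sum_{0\leq e\leq a_jb_E}\ \sup_{|y'|\leq1/2}|g_{E,e}|.$$
This seminorm vanishes exactly on the ideal $\{\underline v>a_j\}$. That ideal contains a power of $\fm$, so $\|\cdot\|_j$ is a norm on a finite dimensional quotient of $\mathcal O$. By (\ref{adapt}), the functional $g\mapsto\partial g/\partial x_j(0)$ is defined on this quotient. Hence
$$\Big|\frac{\partial g}{\partial x_j}(0)\Big|\leq C\|g\|_j\qquad\textnormal{for all }g\in\mathcal O.$$
Now take $g=h_i(\cdot,\delta)$. For $e\leq a_jb_E$, Lemma \ref{peak} and Cauchy's estimate in $y_1$ give $|g_{E,e}|\leq C\sigma_E^{-e}\leq C\delta^{-a_j/2}$.
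\end{proof}

We can now conclude. Since $dh_i=dt_i$ at $p_\delta$, Lemma \ref{deriv} and (\ref{sharp}) imply
$$C^{-1}\delta^{-1-c/2}\leq\Big|\det\frac{\partial(h_1,\dots,h_n)}{\partial(x,w)}(p_\delta)\Big|\leq C\delta^{-1-\frac12\sum a_j}.$$
Letting $\delta\to0$ gives $\sum a_j\geq c$. By Lemma \ref{mono}, every $E\in\mathcal E$ then satisfies
$$c\geq\sum_jv_E(x_j)\geq\sum_ja_j\geq c.$$
So $v_E(x_j)=a_j$ for all $j$, and $E$ is monomial in the coordinates $x$. In particular all the valuations $v_E$ coincide, and $\mathcal E$ has one element. Any two divisors computing $c$ appear on a common log resolution, and our resolution was arbitrary. Hence exactly one divisor computes $c$. \qed

\section{Proof of Theorem \ref{main2} (1)}

In this section $E$ is the only divisor computing $c$. After changing the coordinates $z$ and shrinking $W$, we may assume that $E$ is monomial in $z$, with weights $a_j$. Recall that $\sum a_j=c\leq m$. We rescale by
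$$\zeta_j=\delta^{-a_j/2}z_j,\qquad\eta=w/\delta,\qquad\tilde u=u-(2+c)\ell.$$
Then $\tilde u$ solves (\ref{ke}) in the coordinates $(\zeta,\eta)$. All determinants below are taken in these coordinates. Let $N=2m+1$.

The uniqueness of $E$ enters only through the following integral estimate.

\begin{lemma}\label{moment}
There exist $\epsilon\in(0,1]$ and $C>0$ such that
$$\int_{\{|z|<2r_0\}}(1+|\zeta|^2)^\epsilon\Big(1+\frac{|F|^2}\delta\Big)^{-N}dV(\zeta)\leq C.$$
\end{lemma}

\begin{proof}
We have $dV(\zeta)=\delta^{-c}dV(z)$ and $(1+|\zeta|^2)^\epsilon\leq1+\sum_i|\zeta_i|^{2\epsilon}$. So it suffices to show that
\begin{equation}\label{mom}
\int_{\{|z|<2r_0\}}|z_i|^{2\epsilon}\Big(1+\frac{|F|^2}\delta\Big)^{-N}dV(z)\leq C\delta^s,\qquad s=c+\epsilon a_i,
\end{equation}
for all sufficiently small $\epsilon\geq0$. We choose $\epsilon$ so small that every divisor other than $E$ in (\ref{res}) satisfies $A_j>sb_j$. Note that $s<N$.

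Cover the resolution by finitely many charts as in (\ref{res}). In a chart that does not meet $E$, the bound follows from $(1+|F|^2/\delta)^{-N}\leq\delta^s|F|^{-2s}$. In a chart where $E=\{y_1=0\}$, we have $|z_i\circ\pi|\leq C|y_1|^{a_ib_1}$. With $X=\prod_{j>1}|y_j|^{2b_j}$, the contribution of this chart is at most
$$C\int\prod_{j>1}|y_j|^{2A_j-2}\Big(\int_\C|y_1|^{2sb_1-2}\Big(1+\frac{|y_1|^{2b_1}X}\delta\Big)^{-N}dV(y_1)\Big)dV(y').$$
The inner integral equals $C(\delta/X)^s$. The remaining integral converges because $A_j>sb_j$ for $j>1$.
\end{proof}

Let $L=\log(1+|\zeta|^2)$, and let $\omega_{FS}=\ddbar L$ be the Fubini-Study metric on $\mathbb{CP}^m\supset\C^m_\zeta$.

\begin{lemma}\label{aux}
There exist $C>0$ and a smooth function $\phi=\phi_\delta$ on $\C^m$ such that
$$-C\leq\phi\leq\frac\epsilon4L,\qquad\ddbar\phi\geq\frac\epsilon8\,\omega_{FS},$$
and
$$\det(\phi_{j\bar k})\geq C^{-1}e^\phi\Big(1+\frac{|F|^2}\delta\Big)^{-N}\qquad\textnormal{on }\{|z|\leq r_0\}.$$
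\end{lemma}

\begin{proof}
Let $\chi_0(z)$ be a cut-off function with values in $[0,1]$, equal to $1$ on $\{|z|\leq r_0\}$ and supported in $\{|z|<2r_0\}$. Define a smooth positive function on $\mathbb{CP}^m$ by
$$G=1+\chi_0\,(1+|\zeta|^2)^{m+1+\epsilon/4}\Big(1+\frac{|F|^2}\delta\Big)^{-N}.$$
Let $p=1+\epsilon/(2m+2)$, so that $(p-1)(m+1)+p\epsilon/4\leq\epsilon$. Since $\det(L_{j\bar k})=(1+|\zeta|^2)^{-m-1}$, Lemma \ref{moment} shows that $\int G^p\omega_{FS}^m\leq C$.

By Yau's theorem \cite{Y1}, there is a smooth solution $f$ of the auxiliary equation
$$(\omega_{FS}+\ddbar f)^m=\lambda\,G\,\omega_{FS}^m,\qquad\omega_{FS}+\ddbar f>0,\qquad\sup f=0.$$
The normalizing constant satisfies $C^{-1}\leq\lambda\leq1$. Ko\l odziej's theorem \cite{K} bounds the oscillation of $f$ in terms of $m$, $p$ and $\|G\|_{L^p}$, so $f\geq-C$.

We take $\phi=\frac\epsilon8(2L+f)$. The first two properties are immediate. On $\{|z|\leq r_0\}$,
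$$\det(\phi_{j\bar k})\geq\Big(\frac\epsilon8\Big)^m\lambda\,(1+|\zeta|^2)^{\epsilon/4}\Big(1+\frac{|F|^2}\delta\Big)^{-N},$$
which gives the third.
\end{proof}

On $\Omega\cap\overline W$ we have $\re\eta>0$ and $1+|F|^2/\delta\leq C_0|1+\eta|$. Put
$$\xi=\frac{\eta-1}{\eta+1},\qquad\beta=\omega_{FS}+i\,d\xi\wedge d\bar\xi.$$
Then $|\xi|<1$, and $\beta$ is a K\"ahler metric whose bisectional curvature is bounded above by a universal constant $B\geq0$. For constants $M\geq N+4$ and $C_1>0$, we define the barrier
$$\psi=\phi+|\xi|^2-M\log|1+\eta|-C_1.$$

\begin{lemma}\label{lower}
There exist $M,C_1,C>0$ such that on $\Omega\cap W$,
$$\tilde u\geq\psi,\qquad\tr_\omega\beta\leq Ce^{C(\tilde u-\psi)}.$$
\end{lemma}

\begin{proof}
The term $\log|1+\eta|$ is pluriharmonic and nonnegative, and $|d\xi/d\eta|^2=4|1+\eta|^{-4}$. By Lemma \ref{aux}, $\ddbar\psi\geq\frac\epsilon8\beta$. If $C_1$ is large, then also
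$$\det(\psi_{j\bar k})\geq C^{-1}e^\phi|1+\eta|^{-N-4}\geq e^\psi.$$

We first examine the boundary of $\Omega\cap W$. For fixed $\delta$, both $\psi$ and $\tr_\omega\beta$ are bounded above on $\Omega\cap\overline W$, while $\tilde u\to+\infty$ at $\partial\Omega$. On $\Omega\cap\partial W$ we have $|w|\geq C^{-1}$ by (\ref{incl}), so $\log|1+\eta|\geq\ell-C$. Since $\omega\geq C^{-1}\theta$ in the coordinates $(z,w)$, we also have
$$\tilde u\geq-C\ell,\qquad\phi\leq C\ell,\qquad\log\tr_\omega\beta\leq C\ell,$$
with $C$ independent of $M$. We can therefore fix $M$ so large that
\begin{equation}\label{lat}
\tilde u-\psi\geq\max(0,\log\tr_\omega\beta)\qquad\textnormal{on }\Omega\cap\partial W.
\end{equation}

At an interior minimum of $\tilde u-\psi$ we have $0<\ddbar\psi\leq\omega$, and hence $e^\psi\leq\det(\psi_{j\bar k})\leq e^{\tilde u}$. Together with (\ref{lat}), this proves that $\tilde u\geq\psi$.

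Let $\Delta=\tr_\omega\ddbar$. The Chern-Lu inequality and the lower bound for $\ddbar\psi$ give
$$\Delta\log\tr_\omega\beta\geq-1-B\tr_\omega\beta,\qquad\Delta(\tilde u-\psi)\leq n-\frac\epsilon8\tr_\omega\beta.$$
Let $B_1=8(B+1)/\epsilon$ and $H=\log\tr_\omega\beta-B_1(\tilde u-\psi)$. Then
$$\Delta H\geq\tr_\omega\beta-1-nB_1.$$
Since $\tilde u\geq\psi$, we have $H\leq\log(1+nB_1)$ at an interior maximum. Moreover $H\leq0$ on $\Omega\cap\partial W$ by (\ref{lat}), and $H\to-\infty$ at $\partial\Omega$. Hence $H\leq C$ everywhere.
\end{proof}

Every monomial in the expansion of $F$ has weight at least $1$, so $|F(z)|^2\leq C\sum|z_j|^{2/a_j}$ near $0$. By (\ref{incl}), there is a fixed $\rho>0$ such that the box
$$\mathcal Q_{2\rho}=\{|\zeta|<2\rho,\ |\eta-1|<2\rho\}$$
is contained in $\Omega\cap W$. On the box $\mathcal Q_\rho$ of half the size, (\ref{ahl}) gives $\tilde u\leq C$. There we also have $\psi\geq-C$, and $\beta$ is uniformly equivalent to the Euclidean metric $\theta$ of the coordinates $(\zeta,\eta)$. Lemma \ref{lower} now yields $|\tilde u|\leq C$ and $\omega\geq C^{-1}\theta$. Since $\det(\tilde u_{j\bar k})=e^{\tilde u}$, we conclude that
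$$C^{-1}\theta\leq\omega\leq C\theta\qquad\textnormal{on }\mathcal Q_\rho.$$

Thus $\tilde u$ and its Euclidean Laplacian are bounded, so $e^{\tilde u}$ has an interior H\"older bound. The complex Evans-Krylov estimate \cite{Wa} and Schauder theory bound all derivatives of $\tilde u$ on $\mathcal Q_{\rho/2}$. In particular the curvature is bounded there. This box contains $B_\omega(p_\delta,r)$ for a fixed $r>0$, and the proof of Theorem \ref{main2} is complete. \qed

\section{Proof of Theorem \ref{main1}}\label{sec5}

The defining function of $\Omega$ is plurisubharmonic and proper, and its radial derivative is positive away from the origin. So $\Omega$ is a bounded pseudoconvex domain with smooth real algebraic boundary. At $(0,\dots,0,1)$ it is modelled on
$$\fa=(z_1z_2,\ z_1^3,\ z_2^3,\ z_3,\dots,z_m).$$
We have $|F|^{2(m-1)}\geq|z_1\cdots z_m|^2$, and so $c\geq m-1$. On the other hand, the set where each generator has squared modulus less than $\varepsilon$ has volume $\pi^m\varepsilon^{m-1}(1+\frac13\log\frac1\varepsilon)$. Comparing with (\ref{vol}), we find $c=m-1$ and $k=2$. By (\ref{rate}), the curvature of $\omega$ is unbounded.

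At any point, the holomorphic sectional curvature $H$ is a quartic polynomial on the unit sphere which determines the curvature tensor. Its mean is a fixed multiple of the scalar curvature, so it is the same at all points. A one-sided bound on $H$ therefore bounds its $L^1$ norm on the sphere. As the space of quartics is finite dimensional, it then bounds $|Rm|$. This proves (1).

For (2), suppose that such a metric $\hat\omega$ exists. Yau's Schwarz lemma for volume forms \cite[Theorem 3]{Y2} gives $\hat\omega^n\leq C\omega^n$. By Shi's theorem \cite{S2}, $\hat\omega$ is uniformly equivalent to a complete K\"ahler metric whose curvature has bounded covariant derivatives of all orders. By \cite[Theorem 9]{WY}, there are locally biholomorphic maps $\Phi:\B\to\Omega$ with $\Phi(0)=p_\delta$ and $\Phi^*\hat\omega\geq C^{-1}\theta$. Proposition \ref{main3} then gives
$$C^{-1}\leq e^{u(p_\delta)}|\det\Phi'(0)|^2\leq C\ell^{-1},$$
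which is impossible for small $\delta$. \qed

\medskip

We close by verifying the two other examples mentioned in the introduction.

The domain (\ref{edi}) is modelled at $(0,0,1)$ on $\fa=(z_1z_2(z_1-z_2),z_1^4,z_2^4)$. This ideal is resolved by blowing up the origin and then three points of the exceptional curve. The ratio $A(E)/\ord_E\fa$ is $2/3$ for the first divisor and $3/4$ for the other three. So Theorem \ref{main2} (1) applies, with $a_1=a_2=1/3$.

Next, let $q=z_1^2+z_2^2+z_3^2$ and consider
$$\Omega'=\{|q|^2+(|z_1|^2+|z_2|^2+|z_3|^2)^3+|z_4|^2<1\}\subset\C^4.$$
At $(0,0,0,1)$ it is modelled on $\fa=(q)+\fm^3$. This ideal is resolved by blowing up the origin and then the conic $\{q=0\}$ in the exceptional plane. The two ratios are $3/2$ and $4/3$, so $c=4/3$ is computed by exactly one divisor.

Let $\Phi$ be the chart of Lemma \ref{chart}, and let $Z$ be the $3\times4$ matrix of first derivatives of $z\circ\Phi$ at $0$. The function $q\circ z\circ\Phi$ is bounded by $C\delta^{1/2}$ on $\B$, and its quadratic part has matrix $Z^TZ$. By Cauchy's estimates, the entries of $Z^TZ$ are at most $C\delta^{1/2}$. For each $3\times3$ submatrix $Z'$ of $Z$ we get
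$$|\det Z'|^2=|\det(Z'^TZ')|\leq C\delta^{3/2}.$$
The derivatives of $w\circ\Phi$ at $0$ are at most $C\delta$, so $|\det\Phi'(0)|^2\leq C\delta^{7/2}$. Proposition \ref{main3} (1) gives $e^{u(p_\delta)}\leq C\delta^{-10/3}$, and (\ref{ej}) yields
$$r_\omega(p_\delta)\leq C\delta^{1/48}.$$
Hence the curvature can blow up at a polynomial rate, and the monomial condition in Theorem \ref{main2} (1) cannot be dropped.

\end{document}
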